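# Isospectral closed surfaces in Euclidean three-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth closed surfaces, embedded in $\mathbb R^3$, which have the same Laplace spectrum and are not isometric. The main tool is a single Riemannian tube whose isometric embeddings realize any prescribed finite system of connections (Chapter 1). With it we embed several quotients of one surface simultaneously. This gives isospectral pairs in every genus $g\ge 6$, and isospectral families of arbitrarily large size (Chapter 2). Finally, for every $n\ge 3$ we construct isospectral closed hypersurfaces of $\mathbb R^{n+1}$ which are not homeomorphic (Chapter 3).

**Contents**

Introduction

1. Tubes with many isometric embeddings
   - 1.1 Telescopes and elbows
   - 1.2 One tube for all connections
2. Isospectral surfaces in $\mathbb R^3$
   - 2.1 Simultaneous embedding of quotients
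   - 2.2 Isospectrality and non-isometry
   - 2.3 Examples
3. Isospectral hypersurfaces which are not homeomorphic
   - 3.1 The construction
   - 3.2 Fundamental groups

Bibliography

## Introduction

The isospectral manifolds of this paper lie in Euclidean space as closed, connected, embedded $C^\infty$ hypersurfaces. We obtain

- for every $g\ge 6$, two surfaces of genus $g$ in $\mathbb R^3$ which are isospectral and not isometric (Theorem 2.9(i));
- for every $N$, a family of $N$ surfaces in $\mathbb R^3$ which are isospectral and pairwise non-isometric (Theorem 2.9(ii));
- for every $n\ge 3$, two isospectral hypersurfaces of $\mathbb R^{n+1}$ whose fundamental groups are not isomorphic (Theorem 3.1).

To our knowledge, these are the first examples of each kind.

Two closed Riemannian manifolds are *isospectral* if their Laplace operators on functions have the same eigenvalues with the same multiplicities. Kac [11] asked whether a plane domain can be recovered from its spectrum. The corresponding question for the boundary of a solid body is the following.

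> *Are two smooth closed surfaces in $\mathbb R^3$ with the same spectrum necessarily isometric?*

This question underlies the use of the spectrum as a signature of shapes in geometry processing [15]. One has to ask for isometry rather than congruence, since it is classical that reflecting a bump in a plane produces isometric, non-congruent surfaces (see [18, Chapter 12] and [16]). Positive answers are known within certain classes of surfaces of revolution, by work of Brüning and Heintze [4] and of Zelditch [21].

For abstract manifolds, counterexamples go back to Milnor [12]. Vignéras [20] found the first isospectral hyperbolic surfaces, and Sunada [19] gave a general method based on finite groups. Buser [5] turned this method into a construction in which identical building blocks are glued according to two different graphs. Surfaces of smaller genus were obtained by Brooks and Tse [3] and by Barden and Kang [1]. All these manifolds embed isometrically in Euclidean spaces of high dimension [13], and according to the recent preprint [14] every closed surface has an isometric immersion in $\mathbb R^4$. In codimension one there is no such theorem. For instance, no closed hyperbolic surface lies smoothly in $\mathbb R^3$.

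The earlier results closest to ours are the isospectral surfaces in $\mathbb R^3$ which Buser [5] realized by paper models; see also Brooks [2]. These are assembled from flat pieces, which are easy to bend, whereas a smooth closed surface in $\mathbb R^3$ cannot be flat. The plane domains of Gordon, Webb and Wolpert [9] have corners, and Kac's question for smooth plane domains remains open (see [6]). Strictly convex plane counterexamples have recently been found for the Steklov spectrum [10].

The difficulty in placing a gluing construction in space is that curved blocks tend to be rigid. Once one block is in position, so are its neighbours. Each cycle of the gluing graph then imposes a closing condition. These conditions must hold for two different graphs at once, and the blocks must not meet.

We remove this difficulty in Chapter 1. Using the classical reflection of bumps, we build a tube which can be either short or long, and a tube which can be either straight or bent. Combining these, we show that any finite system of connections between two parallel hyperplanes, with prescribed twists, can be made by disjoint isometric copies of *one* Riemannian tube (Theorem 1.7).

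In Chapter 2 we use this tube in a gluing construction of Buser's type. Every family of almost conjugate, pairwise non-conjugate subgroups of a finite group then gives isospectral, non-isometric surfaces in $\mathbb R^3$ (Theorem 2.6). The surfaces are also isospectral for every operator $\Delta+V(H^2,K)$, where $H$ and $K$ are the mean and Gauss curvatures. This includes the Hamiltonian $\Delta-(H^2-K)$ of a quantum particle confined to the surface [7].

All embeddings of our tube have the same height function. In Chapter 3 this allows us to rotate the surfaces into higher dimensions. A second application of Theorem 1.7 then gives isospectral hypersurfaces of different topological types.

## 1. Tubes with many isometric embeddings

In Section 1.1 we construct two tubes, each with two positions in space. In Section 1.2 we combine them to prove Theorem 1.7, which is the only result of this chapter needed later. All maps and hypersurfaces are $C^\infty$.

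### 1.1 Telescopes and elbows

**Notation 1.1.** Let $n\ge2$. We write points of
$$E=\mathbb R^{n+1}=\mathbb C\times\mathbb R^{n-2}\times\mathbb R$$
as $(w,y,z)$, and call $z$ the *height*. An isometry of $E$ is *horizontal* if it has the form $(w,y,z)\mapsto(\sigma(w),y,z)$. Here $\sigma$ is any isometry of $\mathbb C$, possibly a reflection.

We put $x=\operatorname{Re}w$ and denote the remaining $n$ real coordinates by $u$. Thus $Z=\{|u|=1\}$ is the unit cylinder about the $x$-axis.

**Definition 1.2.** Two embeddings $f,f'$ of an $n$-manifold in $E$ are *companions* if every point has a neighbourhood on which $f'=\sigma\circ f$ for some horizontal isometry $\sigma$.

**Remarks 1.3.** (i) This is an equivalence relation. Companions induce the same metric and the same height function. At each point, their second fundamental forms agree up to sign.

(ii) The isometry $\sigma$ need not be the same everywhere, even on a connected manifold. Suppose an open collar of the hypersurface lies in a hyperplane. On this collar, $\sigma$ agrees with its composition with the reflection in that hyperplane. We may therefore use these two isometries on the two sides of the collar and still obtain a smooth map.

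**Lemma 1.4 (Telescope).** *For every $\ell\ge0$ there are companion embeddings $f,f':Z\to\{|u|\le1\}$ with the following properties.*

(i) *On $\{x\le0\}$, both are the identity. On $\{x\ge4\}$, $f$ is the identity and $f'$ is the translation by $\ell$ in the $x$-direction.*

(ii) *The part $\{0<x<4\}$ of $Z$ is mapped into $\{0<x<4\}$ by $f$, and into $\{0<x<4+\ell\}$ by $f'$.*

*Proof.* Both images will be hypersurfaces of revolution. Put $r=|u|$, and start with a smooth profile curve in the $(x,r)$-plane consisting of four parts.

- (a) It follows $r=1$ up to $x=\frac12$.
- (b) Next $r$ decreases strictly from $1$ to $\frac14$, while $x$ increases weakly from $\frac12$ to $\frac32$. We require $x=1$ for $\frac12\le r\le\frac34$.
- (c) It follows $r=\frac14$ up to $x=3$.
- (d) It returns to $r=1$ as a graph over $3\le x\le\frac72$, and stays there.

Write $\ell=2Nh$ with $N\in\mathbb N$ and $0\le h\le1$. Choose disjoint closed intervals $I_1>I_2>\dots>I_{2N}$ in $(\frac12,\frac34)$. Let $\chi_j(r)$ be a smooth monotone function which is $0$ above $I_j$ and $1$ below $I_j$. Put
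$$\psi=h\sum_{j=1}^{2N}(-1)^{j-1}\chi_j,\qquad \psi'=h\sum_{j=1}^{2N}\chi_j .$$
Then $0\le\psi\le1$, and $\psi$ vanishes outside $(\frac12,\frac34)$. The function $\psi'$ increases from $0$ to $\ell$ as $r$ decreases.

For the first profile, add $\psi(r)$ to $x$ on part (b). For the second, add $\psi'(r)$ on part (b), and add $\ell$ on parts (c) and (d). In both cases part (b) is a graph over $\frac14<r<1$. It lies in $\{\frac12\le x\le2\}$ in the first case and in $\{\frac12\le x\le2+\ell\}$ in the second, so it does not meet part (d). Hence both profiles are simple.

Over $I_j$, the two profiles differ by a translation in $x$ if $j$ is odd, and by a reflection in $x$ if $j$ is even. Elsewhere they differ locally by translations. Let $f$ parametrize the first hypersurface and be the identity on both ends. Define $f'$ by composing $f$ with these translations and reflections, as in Remark 1.3(ii). ∎

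**Lemma 1.5 (Elbow).** *Let $0<|\beta|<\pi$. There are $R>0$ and companion embeddings $f,f':Z\to E$ such that both are the identity on $\{x\le-R\}$, while on $\{x\ge R\}$ the map $f$ is the identity and $f'$ is the rotation $w\mapsto e^{i\beta}w$.*

*Proof.* By symmetry we may assume $\beta>0$. Put $\alpha=\beta/2$ and $t+is=e^{-i\alpha}w$. Consider the hyperplanes
$$\Pi=\{t=0\},\qquad P=\{x=0\}=\{t=s\tan\alpha\}.$$
The reflections $\sigma_\Pi$ and $\sigma_P$ in them are horizontal, and $\sigma_\Pi\sigma_P$ is the rotation $w\mapsto e^{i\beta}w$.

Close off the negative half of $Z$ by a rotationally symmetric cap in $\{x\le0\}$ which coincides with $P$ near the origin. Apply the shear $x\mapsto x-(\operatorname{Im}w)\tan\alpha$, which preserves $Z$. The result lies in $\{t\le0\}$ and coincides with $\Pi$ in some ball $D$ about the origin.

Let $\chi:\Pi\to[0,1]$ be a radial cut-off function which is $1$ near the origin. In $D$, replace $\Pi$ by the graph
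$$t=\chi\, s\tan\alpha .$$
We take the support of $\chi$ so small that the change takes place in the interior of $D$. The new hypersurface $S_0$ is embedded, coincides with $P$ in a smaller ball $D_0$ about the origin, and lies in the closed cone
$$C=\{t\le\max(0,s\tan\alpha)\}.$$
On the positive $x$-axis we have $t>0$ and $s<0$. So $C$ meets this half-axis only at the origin.

Remove from $S_0$ a small disc about the origin and insert a neck of revolution about the $x$-axis. The neck starts with a flat annulus in $P$, turns inside $D_0$ into a thin cylinder in $\{x>0\}$, and far out widens to $Z$. If the cylinder is thin enough and the widening is far enough out, the part of the neck outside $D_0$ misses $C$. We obtain an embedded hypersurface $S$ which equals $Z$ outside a compact set.

All choices can be made uniformly for the angles in $[0,\alpha]$, and the angle $0$ gives a hypersurface of revolution. Varying the angle therefore yields a parametrization $f:Z\to S$ which is the identity on both ends.

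To define $f'$, compose $f$ with

- the identity on the unchanged part of the sheared cap,
- $\sigma_\Pi$ on the graph,
- $\sigma_\Pi\sigma_P$ on the neck.

These parts overlap in collars lying in $\Pi$ and in $P$, so $f'$ is a smooth immersion. As sets, the new graph and neck are the images of the old ones under $s\mapsto-s$. The unchanged part still lies in $\{t\le0\}$ and meets $D$ only in $\Pi$. Hence the argument used for $S$ shows that $f'$ is an embedding. ∎

Enlarging $R$, we may assume that $f$ maps $\{|x|<R\}$ into $\{|x|<R\}$. We may also assume, for both $f$ and $f'$, that the two solid half-cylinders bounded by the ends are disjoint and meet the image only in these ends.

In both lemmas we call $f$ the *resting* position and $f'$ the *active* position.

### 1.2 One tube for all connections

For $\varepsilon>0$, $p\in\mathbb C$ and $\theta\in\mathbb R$, we parametrize the vertical cylinder of radius $\varepsilon$ over $p$ by
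$$\iota_{p,\theta}\big((\omega,\eta),z\big)=(p+\varepsilon e^{i\theta}\omega,\ \varepsilon\eta,\ z),\qquad(\omega,\eta)\in S^{n-1}\subset\mathbb C\times\mathbb R^{n-2}.$$

**Lemma 1.6 (Switch).** *Let $\gamma$ be a simple polygonal arc in $\mathbb C$ from $p$ to $q$ which is not a straight segment. Suppose that its last direction is $e^{i\theta}$ times its first direction. Put*
$$\hat\gamma=\big(\{p\}\times[0,\tfrac12]\big)\cup\big(\gamma\times\{\tfrac12\}\big)\cup\big(\{q\}\times[\tfrac12,1]\big)\subset\{y=0\}.$$
*For all sufficiently small $\varepsilon$ there are companion embeddings $f,f':S^{n-1}\times[0,1]\to E$, mapping the interior into $\{0<z<1\}$, such that:*

(i) *near the lower boundary, $f=f'=\iota_{p,0}$;*

(ii) *near the upper boundary, $f=\iota_{p,0}$ and $f'=\iota_{q,\theta}$;*

(iii) *the images of $f$ and $f'$ lie within distance $O(\varepsilon)$ of $\{p\}\times[0,1]$ and of $\hat\gamma$, respectively.*

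*Proof.* We may assume that $p=0$ and that the first direction is $1$. Let the segments of $\gamma$ have lengths $L_0,\dots,L_k$ and unit directions $v_0,\dots,v_k$, where $k\ge1$. Write $v_j=e^{i\beta_j}v_{j-1}$ with $0<|\beta_j|<\pi$.

Choose a smooth simple curve in the $(x,z)$-plane which comes up along the $z$-axis, turns onto the positive $x$-axis and runs along it. It then turns upward, returns to the $z$-axis at a great height, and continues up this axis. Take the tube of radius $1$ about the curve. Parametrize it using the unit normal of the plane curve and constant vectors perpendicular to its plane. This frame is the same at both ends.

Along the part on the $x$-axis, replace consecutive portions of the tube by

$$\text{telescope},\ \ \text{elbow}(\beta_1),\ \ \text{telescope},\ \ \dots,\ \ \text{elbow}(\beta_k),\ \ \text{telescope},$$

all in resting position. If the curve is large enough, the result is embedded. By Lemma 1.4(ii), the size required does not depend on the extension lengths of the telescopes. Now scale by $\varepsilon$, raise by $\frac12$, and cut off at the heights $0$ and $1$. After reparametrizing the interval, this defines $f$.

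To define $f'$, put all telescopes and elbows into active position. Each of them moves the entire part of the tube following it by a horizontal isometry. Thus $f'$ differs from $f$ locally by horizontal isometries, and the upper end is rotated by $\sum\beta_j\equiv\theta \pmod{2\pi}$.

Let $\ell_j$ be the extension length of the $j$-th telescope after scaling. The axis of the upper end then stands over the point
$$\varepsilon c+\sum_{j=0}^k\ell_jv_j ,$$
where $c\in\mathbb C$ depends neither on $\varepsilon$ nor on the $\ell_j$. We have $\sum L_jv_j=q$, and $v_0,v_1$ are linearly independent over $\mathbb R$. So we can choose $\ell_j=L_j+O(\varepsilon)>0$ such that this point is exactly $q$. Properties (i)–(iii) follow.

It remains to see that $f'$ is injective for small $\varepsilon$. Away from the vertices of $\hat\gamma$, its image consists of embedded pieces in disjoint thin solid cylinders along the segments. In a fixed small neighbourhood of a vertex, the image comes from a scaled copy of one fixed embedded hypersurface with two cylindrical ends. This is the first bend, an active elbow, or the returning piece. Its horizontal ends have been replaced by telescopes, which stay inside the same solid cylinders. So no self-intersection occurs there either. ∎

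We again call $f$ resting and $f'$ active.

**Theorem 1.7.** *Let $p_1,\dots,p_m,q_1,\dots,q_m\in\mathbb C$ be distinct, and let $\theta_1,\dots,\theta_m\in\mathbb R$. Put $T=S^{n-1}\times[0,m]$. For all sufficiently small $\varepsilon$ there are embeddings $f_1,\dots,f_m:T\to E$, mapping the interior into $\{0<z<m\}$, such that:*

(i) *any two of them are companions, so they all induce the same metric on $T$;*

(ii) *their images are pairwise disjoint;*

(iii) *$f_e=\iota_{p_e,0}$ near the lower boundary, and $f_e=\iota_{q_e,\theta_e}$ near the upper boundary.*

*Proof.* For each $j$, choose an arc $\gamma_j$ from $p_j$ to $q_j$ as in Lemma 1.6, with angle $\theta_j$, which avoids the other $2m-2$ points. To find one, fix short initial and final segments with the required directions and join them by a polygonal path. Different arcs may cross.

Take the switch belonging to $\gamma_j$ and raise it into the slab $\{j-1\le z\le j\}$. On $S^{n-1}\times[j-1,j]$, define $f_e$ to be this $j$-th switch

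- in resting position, translated so that it stands over $p_e$, if $j<e$;
- in active position, if $j=e$;
- in resting position, rotated by $\theta_e$ about its axis and translated so that it stands over $q_e$, if $j>e$.

By Lemma 1.6(i) and (ii), these maps fit together to an embedding satisfying (iii). On the $j$-th portion of $T$, every $f_e$ is a companion of the $j$-th switch. This gives (i).

In the $j$-th slab, the image of $f_j$ is $O(\varepsilon)$-close to the raised curve $\hat\gamma_j$. Every other image is $O(\varepsilon)$-close to the vertical segment over $p_e$ or $q_e$. These curves are pairwise disjoint, which gives (ii) for small $\varepsilon$. ∎

## 2. Isospectral surfaces in $\mathbb R^3$

We now join simple closed surfaces by tubes, following the coset graphs of a finite group as in [5]. In Section 2.1 we embed finitely many quotients of the resulting surface at once. In Section 2.2 we compare these quotients, and in Section 2.3 we choose the groups.

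### 2.1 Simultaneous embedding of quotients

**Notation 2.1.** These definitions apply to every $n\ge2$.

(i) A *plate* is a closed convex hypersurface of $E$, rotationally symmetric about the $z$-axis, whose top and bottom faces are flat discs of radius $2$.

To make a *port* at a point $p\in\mathbb C$ of a face, remove the disc of radius $2\varepsilon$ about $p$ and smoothly insert a neck of revolution. The neck points away from the plate, narrows to the vertical cylinder of radius $\varepsilon$, and ends at distance $1$ from the face. We use the same neck for all ports. The plate with its ports is a sphere with holes.

(ii) For $a\ge2$, let $Q_a$ be a plate with ports on its bottom face at the $a$-th roots of unity. It is invariant under the rotation $\rho:w\mapsto e^{2\pi i/a}w$. Parametrize the boundary sphere over $1$ by the restriction $c_0$ of $\iota_{1,0}$, and the others by $c_\nu=\rho^\nu\circ c_0$. Then $c_\nu$ is the restriction of $\iota_{q,\theta}$, where $\theta=2\pi\nu/a$ and $q=e^{i\theta}$.

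For the rest of this chapter, $n=2$.

**Construction 2.2.** Let $G$ be a finite group. Choose *rotation elements* $s_1,\dots,s_k\in G$, of orders $a_i\ge2$, and *free elements* $t_1,\dots,t_l\in G$. Repetitions are allowed.

Let $B$ be a plate with $k+2l$ ports on its top face. We label them by $i$ for $1\le i\le k$, and by $j^+,j^-$ for $1\le j\le l$. The boundary circle over a point $p$ is parametrized by $\iota_{p,0}$. Let $T=S^1\times[0,m]$ carry a metric which, near both ends, is that of the cylinder of radius $\varepsilon$.

Take a copy $B_g$ of $B$ for every $g\in G$. To each port of each copy, attach the lower end of a copy of $T$. The upper ends are attached as follows, always by means of the given parametrizations.

- For each $i$, form $(G\times Q_{a_i})/\!\sim$, where $(gs_i,\xi)\sim(g,\rho\xi)$. This consists of one copy of $Q_{a_i}$ for each coset $g\langle s_i\rangle$. Attach the tube from port $i$ of $B_g$ to the circle $[g,c_0]$.
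- For each $j$ and each $g\in G$, take a copy of $Q_2$. Attach the tube from port $j^+$ of $B_g$ to its circle $c_0$, and the tube from port $j^-$ of $B_{gt_j}$ to its circle $c_1$.

All pieces are cylindrical near their boundaries, so we obtain a closed Riemannian surface $M$. It is connected if the $s_i$ and $t_j$ generate $G$.

Left multiplication defines an isometric action of $G$ on $M$. The copy of $Q_{a_i}$ belonging to $g\langle s_i\rangle$ has stabilizer $g\langle s_i\rangle g^{-1}$. All other pieces are permuted freely.

Call a subgroup $\Gamma\subset G$ *admissible* if it meets every conjugate of every $\langle s_i\rangle$ trivially. Such a group permutes the pieces freely and acts freely on $M$. If $d=[G:\Gamma]$, then $\Gamma\backslash M$ consists of $d(k+2l)$ tubes and $d\,(1+l+\sum1/a_i)$ spheres with holes. When it is connected, its genus is therefore
$$1+d\Big(k+l-1-\sum_{i=1}^k\frac1{a_i}\Big).\tag{1}$$

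**Theorem 2.3.** *Let $\Gamma_1,\dots,\Gamma_N\subset G$ be admissible. Then $\varepsilon$ and the Riemannian tube $T$ can be chosen so that the disjoint union of the surfaces $\Gamma_\mu\backslash M$ embeds isometrically in $\mathbb R^3$, with the following properties.*

(i) *The copies of $B$ are horizontal translates of each other, lying over disjoint discs. Their bottom faces form the set of lowest points.*

(ii) *The height and the squared mean curvature of $\Gamma_\mu\backslash M$ pull back to $G$-invariant functions on $M$ which do not depend on $\mu$.*

*Proof.* Identify each piece of each quotient with its model by choosing a lift to $M$. Every tube then joins a port of a copy of $B$ to some circle $c_\nu$ of a copy of some $Q_a$. This pattern depends only on the group data, and not on $\varepsilon$ or $T$. Let $m$ be the total number of tubes in all the quotients.

Place all plates, by translations, over pairwise disjoint discs in $\mathbb C$. Choose the heights so that the ports of the copies of $B$ end at height $0$, and those of the copies of the $Q_a$ end at height $m$.

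The $e$-th tube must now start as $\iota_{p_e,0}$ and end as $\iota_{q_e,\theta_e}$. Here $p_e$ and $q_e$ are the centres of its two ports, and $\theta_e$ is the appropriate angle $2\pi\nu/a$. These $2m$ points are distinct and independent of $\varepsilon$.

Choose $\varepsilon$ and $f_1,\dots,f_m$ by Theorem 1.7, and give $T$ the metric which they all induce. The tubes are disjoint, and their interiors lie in $\{0<z<m\}$, which contains no point of a plate or port. Hence the pieces fit together to an isometric embedding satisfying (i).

Each model piece has a well-defined height function and squared mean curvature. For $T$ this follows from Remark 1.3(i). On $Q_a$ both functions are invariant under $\rho$. They therefore define $G$-invariant functions on $M$, which proves (ii). ∎

### 2.2 Isospectrality and non-isometry

Two subgroups of a finite group are *almost conjugate* if they meet each conjugacy class in the same number of elements. We use Sunada's theorem in the following form.

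**Proposition 2.4** ([19]). *Let a finite group $G$ act isometrically on a closed Riemannian manifold $M$, and let $\Gamma_1,\Gamma_2$ be almost conjugate subgroups acting freely. Let $W$ be a $G$-invariant smooth real function. Then $\Delta+W$ has the same spectrum on $\Gamma_1\backslash M$ and on $\Gamma_2\backslash M$. The same holds for the Hodge Laplacian on $p$-forms, for every $p$.*

*Proof.* Each eigenspace on $M$ is a finite-dimensional representation of $G$. Let $\chi$ be its character. The multiplicity of the eigenvalue on $\Gamma_\mu\backslash M$ is $|\Gamma_\mu|^{-1}\sum_{\gamma\in\Gamma_\mu}\chi(\gamma)$, and this does not depend on $\mu$. ∎

To exclude accidental isometries, we put a small asymmetric mark on $B$.

**Proposition 2.5.** *In Theorem 2.3, suppose that the $s_i$ and $t_j$ generate $G$. One can push a small part of the bottom face of $B$ downward, in the same way on all copies, so that $\Gamma_\mu\backslash M$ and $\Gamma_\nu\backslash M$ are isometric only if $\Gamma_\mu$ and $\Gamma_\nu$ are conjugate. The surfaces remain embedded, and Theorem 2.3(ii) remains valid.*

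*Proof.* Let $\Omega\subset\mathbb C$ be a bounded convex domain with smooth boundary of positive curvature and with no nontrivial symmetry. Let $\phi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. On $(0,1)$ we require that $\phi'<0$ and that $\phi''$ has exactly one zero. For example, take $\phi'(\tau)$ proportional to $e^{-1/(\tau(1-\tau))}$.

Put $\delta(w)=\operatorname{dist}(w,\Omega)$ and consider the graph of $-\phi\circ\delta$. On $\{0<\delta<1\}$, the Hessian determinant of this function is $\phi'(\delta)\phi''(\delta)\kappa$, where $\kappa>0$ is the curvature of the level curve of $\delta$. So over this annulus the Gauss curvature vanishes along a single curve only. Scale the graph by a small factor $\lambda$ and insert it in the bottom face of $B$. This preserves embeddedness and property (ii).

By a *flat region* we mean a component of the interior of $\{K=0\}$. Before the change, the quotients have only countably many flat regions. The change removes small discs from the regions containing the bottom faces. It also creates one new region on each copy of $B$, isometric to $\lambda\Omega$, which we call a *mark*. Choose $\lambda$ small and outside a countable set. Then the marks are the only flat regions of area $\lambda^2|\Omega|$.

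Let $\pi_\mu,\pi_\nu$ be the quotient maps, and let $F:\Gamma_\mu\backslash M\to\Gamma_\nu\backslash M$ be an isometry. It carries marks to marks. Since $\Omega$ has no symmetry, there is $g\in G$ such that
$$F\circ\pi_\mu=\pi_\nu\circ g$$
on the mark of $B_1$. Both sides are local isometries of the connected surface $M$, so they agree everywhere.

For $\gamma\in\Gamma_\mu$ it follows that $\pi_\nu(B_{g\gamma})=\pi_\nu(B_g)$, that is, $g\gamma g^{-1}\in\Gamma_\nu$. The two quotients have the same area, so the two subgroups have the same order. Hence they are conjugate. ∎

Combining Theorem 2.3 with Propositions 2.4 and 2.5, we obtain the following.

**Theorem 2.6.** *Let $G$ be generated by rotation elements $s_1,\dots,s_k$ and free elements $t_1,\dots,t_l$. Let $\Gamma_1,\dots,\Gamma_N$ be admissible subgroups of index $d$ which are almost conjugate and pairwise non-conjugate. Then there are $N$ closed connected surfaces, smoothly embedded in $\mathbb R^3$ and of genus* (1)*, which are isospectral and pairwise non-isometric. They are also isospectral for $\Delta+V(H^2,K)$, for every smooth function $V:\mathbb R^2\to\mathbb R$.*

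If $k=0$, every subgroup is admissible. So the theorem applies to every family of almost conjugate, pairwise non-conjugate subgroups of a finite group.

### 2.3 Examples

The almost conjugate subgroups used here are well known. Those in Example 2.8 go back to Gerst [8], and were used for Riemann surfaces by Buser [5].

**Example 2.7: Genus 6 to 9.** Let $G=\mathrm{GL}_3(\mathbb F_2)$ or $G=\mathrm{GL}_2(\mathbb F_3)$. Let $\Gamma_1$ be the stabilizer of a nonzero vector, and $\Gamma_2$ the stabilizer of a nonzero covector. The index is $d=7$ or $d=8$, respectively.

A matrix fixes as many vectors as covectors. So the two permutation characters agree, and the subgroups are almost conjugate. They are not conjugate, because $\Gamma_1$ fixes no nonzero covector.

The simple group $\mathrm{GL}_3(\mathbb F_2)$, of order $168$, is generated by two elements of order $7$. Indeed, a subgroup containing two Sylow $7$-subgroups contains eight, so it has index at most $3$ and is the whole group. Since $|\Gamma_\mu|=24$, admissibility holds whether we treat these generators as rotation elements or as free elements. For $(k,l)=(2,0),(1,1),(0,2)$, formula (1) gives the genera $6,7,8$.

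The group $\mathrm{GL}_2(\mathbb F_3)$ is generated by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Taking both as free elements gives genus $9$.

**Example 2.8: Genus at least 10.** Let $G$ be the group of the $32$ affine bijections $\xi\mapsto v\xi+b$ of $\mathbb Z/8$, written $(v,b)$. Put
$$\Gamma_1=\{(1,0),(3,0),(5,0),(7,0)\},\qquad\Gamma_2=\{(1,0),(3,4),(5,4),(7,0)\}.$$
Each element $(v,b)$ of $\Gamma_2$ has a fixed point in $\mathbb Z/8$, and is therefore conjugate to $(v,0)$. So the subgroups are almost conjugate. They are not conjugate, since the elements of $\Gamma_2$ have no common fixed point.

We take $l=0$ and the following rotation elements.

| Rotation elements | Orders | Genus |
|---|---|---|
| $(1,1),\ (7,1),\ (3,1)$ | $8,2,4$ | $10$ |
| $(1,1),\ (7,1),\ (5,1)$ | $8,2,8$ | $11$ |
| $(1,1),\ (3,1),\ (5,2)$ | $8,4,4$ | $12$ |
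| $(1,1),\ (3,1),\ (5,1)$ | $8,4,8$ | $13$ |

Each triple generates $G$, because $(1,1)$ generates the translations and the other two multipliers generate $(\mathbb Z/8)^\times$.

In each of the cyclic groups involved, the unique involution is $(7,1)$ or $(1,4)$. Neither has a fixed point in $\mathbb Z/8$. Hence $\Gamma_1$ and $\Gamma_2$ are admissible.

By (1), each additional rotation element $(7,1)$ raises the genus by $4$. Thus every genus $g\ge10$ occurs.

**Theorem 2.9.** (i) *For every $g\ge6$ there are two closed connected surfaces of genus $g$, smoothly embedded in $\mathbb R^3$, which are isospectral and not isometric.*

(ii) *For every $N$ there are $N$ closed connected surfaces, smoothly embedded in $\mathbb R^3$, which are isospectral and pairwise non-isometric.*

*Proof.* Part (i) follows from Theorem 2.6 and the two examples. For (ii), take $G,\Gamma_1,\Gamma_2$ from Example 2.8. The $2^r$ subgroups $\Gamma_{\mu_1}\times\dots\times\Gamma_{\mu_r}$ of $G^r$ are almost conjugate and pairwise non-conjugate. Apply Theorem 2.6 with $k=0$ and $2^r\ge N$. ∎

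**Remarks 2.10.** (i) Our surfaces contain open planar pieces, so they are not real-analytic. We do not decide the question for analytic surfaces, or for genus at most $5$.

(ii) The method depends on codimension one. In codimension zero, two rigid motions which agree on an open set are equal, so Remark 1.3(ii) has no analogue. We make no claim about the spectra of the solid bodies bounded by our surfaces.

## 3. Isospectral hypersurfaces which are not homeomorphic

The spectrum of a closed surface determines its Euler characteristic. Hence isospectral closed connected surfaces in $\mathbb R^3$ are homeomorphic. We now show that the corresponding statement fails in every higher dimension.

**Theorem 3.1.** *For every $n\ge3$ there are two closed connected hypersurfaces, smoothly embedded in $\mathbb R^{n+1}$, which are isospectral on functions and on $p$-forms for all $p$, and whose fundamental groups are not isomorphic.*

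We construct the hypersurfaces in Section 3.1 and distinguish them in Section 3.2. Throughout, $G,\Gamma_1,\Gamma_2$ are as in Example 2.8.

### 3.1 The construction

*Step 1: Two disconnected surfaces.* Apply Construction 2.2 with $k=0$ and with the two free elements $(3,0)$ and $(5,0)$. These generate only $\Gamma_1$. Call the resulting disconnected surface $\Sigma$; the group $G$ acts freely on it.

By Theorem 2.3 we may assume that $\Sigma_1=\Gamma_1\backslash\Sigma$ and $\Sigma_2=\Gamma_2\backslash\Sigma$ are disjointly embedded in $\mathbb C\times\mathbb R$. Their heights come from one $G$-invariant function $z$ on $\Sigma$. Each $\Sigma_\mu$ contains eight copies of $B$.

*Step 2: Rotation.* Choose a constant $c>\max z$ and put $r=c-z$. The map
$$\Sigma_\mu\times S^{n-2}\to\mathbb C\times\mathbb R^{n-1}=E,\qquad(\xi,\zeta)\mapsto\big(w(\xi),\,r(\xi)\zeta\big)$$
is an embedding. It induces the metric $g_\Sigma+r^2g_{S^{n-2}}$. Its image is thus isometric to the quotient by $\Gamma_\mu$ of one Riemannian $G$-manifold $\Sigma\times S^{n-2}$, which does not depend on $\mu$.

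*Step 3: New ports.* Let $b=\max r$. Both hypersurfaces lie in the solid cylinder $\{|y|^2+z^2\le b^2\}$ of $E$. By Theorem 2.3(i), they meet its boundary exactly in the rotated bottom faces of the copies of $B$.

Let $p\in\mathbb C$ be the centre of such a face. Near $(p,0,b)$ the hypersurface is the graph $z=\sqrt{b^2-|y|^2}$. Using a cut-off function, raise this graph to $z=b$ near that point. The raised part lies outside the open solid cylinder, so the hypersurface remains embedded.

On the new flat piece, make an upward port at $p$, of a new small radius $\varepsilon$. Do this in the same way, up to horizontal translation, for every copy of $B$. Then translate vertically so that these ports end at height $0$.

The resulting hypersurfaces with boundary are isometric to $\Gamma_\mu\backslash Y$. Here $Y$ is obtained from $\Sigma\times S^{n-2}$ by the same change for every $g\in G$. Thus $Y$ is a Riemannian $G$-manifold with one parametrized boundary sphere $\partial_gY$ for each $g\in G$.

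*Step 4: New tubes.* Let $s=(1,1)\in G$, which has order $8$. Form $(G\times Q_8)/\!\sim$ with $(gs,\xi)\sim(g,\rho\xi)$, where $Q_8$ now has dimension $n$. Join $\partial_gY$ to $[g,c_0]$ by a copy of an $n$-dimensional tube $T$, and call the result $X$.

Then $X$ is closed, and $G$ acts on it by isometries. It is connected, because $s$ and $\Gamma_1$ generate $G$. The subgroups $\Gamma_1,\Gamma_2$ act freely, since they contain no nontrivial translation. By Proposition 2.4, the manifolds $X_\mu=\Gamma_\mu\backslash X$ are isospectral on functions and on all $p$-forms.

Each $X_\mu$ consists of $\Gamma_\mu\backslash Y$, one copy of $Q_8$, and eight tubes. Place the two copies of $Q_8$ disjointly, with their ports ending at height $16$, so that all $32$ port centres are distinct in $\mathbb C$. Choose $\varepsilon$ and the metric of $T$ by Theorem 1.7 with $m=16$. As in the proof of Theorem 2.3, the pieces fit together to isometric embeddings of $X_1$ and $X_2$ in $\mathbb R^{n+1}$.

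### 3.2 Fundamental groups

**Lemma 3.2.** *The components of $\Sigma_1$ have genera $2,2,3,5$. Those of $\Sigma_2$ have genera $3,3,3,3$.*

*Proof.* The components of $\Sigma_\mu$ correspond to the orbits of $\Gamma_1$ acting from the right on $\Gamma_\mu\backslash G$. By the count leading to (1), an orbit with $d$ elements gives a component of genus $1+d$.

For $\mu=1$, the orbit sizes are those of $\Gamma_1$ on $\mathbb Z/8$. These orbits are $\{0\}$, $\{4\}$, $\{2,6\}$ and $\{1,3,5,7\}$.

For $\mu=2$ there are again four orbits, because the two permutation characters agree. None is a single point, because $\Gamma_1$ and $\Gamma_2$ are not conjugate. As there are eight cosets, each orbit has two elements. ∎

*Proof of Theorem 3.1.* Only the statement about fundamental groups remains to be proved. Let $A_g$ be the fundamental group of the product of $S^{n-2}$ with the closed orientable surface of genus $g$.

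Since $n\ge3$, removing balls does not change fundamental groups, and the tubes and $Q_8$ are simply connected. The graph describing the gluing of $X_\mu$ has five vertices and eight edges. Its fundamental group is therefore the free group $F_4$. By van Kampen's theorem and Lemma 3.2,
$$\pi_1X_1\cong A_2*A_2*A_3*A_5*F_4,\qquad\pi_1X_2\cong A_3*A_3*A_3*A_3*F_4 .$$

The group $A_g$ is a surface group if $n\ge4$, and the product of a surface group with $\mathbb Z$ if $n=3$. For $g\ge2$ it is freely indecomposable and not cyclic. Different values of $g$ give different first Betti numbers.

By the theorems of Grushko and Kurosh (see [17]), a finitely generated group is the free product of a free group and finitely many nontrivial freely indecomposable groups other than $\mathbb Z$. The latter factors are unique up to order and isomorphism. The factor $A_5$ occurs in $\pi_1X_1$ but not in $\pi_1X_2$, so the two groups are not isomorphic. ∎
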